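\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\Ra{\mathbb R}
\newcommand\Za{\mathbb Z}
\newcommand\Ta{\mathbb T}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cM{\mathcal M}
\newcommand\cS{\mathcal S}
\newcommand\cG{\mathcal G}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\fm{\mathfrak m}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

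\title[Local rigidity in the weak topology]{Isometric actions, property $(T)$, and local rigidity in the weak topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a discrete group with property $(T)$ act minimally by isometries
on a closed manifold. Fisher and Margulis proved that a smooth action
whose generators are $C^k$ close to the given ones, $k>1$, is smoothly
conjugate to it. We prove that it is enough for the generators and
their Jacobian determinants to be close in $L^1$. Neither minimality
nor the condition on Jacobians can be omitted from this statement. In
particular, every smooth volume preserving action which is $C^0$ close
to the given one is smoothly conjugate to it.

The main step is a global theorem: a smooth action of such a group
which has, for an absolutely continuous invariant measure, a measurable
minimal isometric factor of full dimension is a smooth finite cover of
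that factor.
\end{abstract}

\maketitle

\section{\bf Introduction}

Our main result is the following local rigidity theorem.

\begin{theorem}\label{thm:main}
Let $\G$ be a discrete group with property $(T)$ and $K$ a finite
symmetric generating set. Let $\rho$ be a minimal smooth isometric
action of $\G$ on a closed connected Riemannian manifold $X$. There are
constants $\delta_0,C>0$ with the following property. Let
$1<r\le\infty$ and let $\rho'$ be an action of $\G$ on $X$ by $C^r$
diffeomorphisms such that
\[
\delta=\max_{s\in K}d_w(\rho'(s),\rho(s))<\delta_0 .
\]
Then there is a diffeomorphism $\Psi$, of class $C^{r-\kappa}$ for
every $\kappa>0$, such that $\Psi\circ\rho'(\g)=\rho(\g)\circ\Psi$ for
all $\g\in\G$ and $d_w(\Psi,\Id)\le C\sqrt\delta$.
\end{theorem}

Here $C^{\infty-\kappa}$ means $C^\infty$, and $d_w$ is defined as
follows. We scale the metric $g$ of $X$ to have volume one, and write
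$J_\varphi$ for the absolute value of the Jacobian determinant of
$\varphi$.

\begin{defn}
The {\em weak distance} between two diffeomorphisms of $X$ is
\[
d_w(\varphi,\varphi')=\int_X\big(\dist(\varphi x,\varphi'x)
+|J_\varphi(x)-J_{\varphi'}(x)|\big)\,d\vol(x).
\]
\end{defn}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The distance $d_w$ induces the weak topology of ergodic theory on
nonsingular transformations. It gives no control on the size of the
derivative at any point.
\item If $\rho'$ preserves $\vol$, the second term vanishes. The theorem
then applies to all actions which are $C^0$ close to $\rho$, or merely
close in measure.
\item An isometric action is minimal as soon as it has one dense orbit.
The theorem is false without minimality, and false if the Jacobians are
omitted from $d_w$; see Appendix \ref{app}.
\end{enumerate}

We deduce Theorem \ref{thm:main} from a statement in which nothing is
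assumed to be small.

\begin{theorem}\label{thm:factor}
Let a discrete group $\G$ with property $(T)$ act on a closed connected
manifold $X$ by $C^r$ diffeomorphisms, $r>1$, preserving an absolutely
continuous probability measure $\nu$. Let $\G$ act minimally by
isometries on a closed connected Riemannian manifold $Y$ with
$\dim Y\ge\dim X$, and let $\Psi:X\to Y$ be measurable and equivariant
$\nu$-almost everywhere. Then $\nu$ is equivalent to volume,
$\dim Y=\dim X$, and $\Psi$ agrees almost everywhere with a covering map
which is a local diffeomorphism of class $C^{r-\kappa}$ for every
$\kappa>0$.
\end{theorem}

Local rigidity of isometric actions was first studied by Zimmer, who
found invariant metrics for ergodic volume preserving perturbations
\cite{Z1}. Benveniste obtained conjugacies for cocompact lattices of
higher rank \cite{Be}. Fisher and Margulis \cite[Theorem 1.1]{FM} proved
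that every isometric action of a discrete group with property $(T)$ is
$C^{\infty,\infty}$ locally rigid, and $C^{k,k-\kappa}$ locally rigid for
$k>1$. Later work replaces property $(T)$ by cohomological hypotheses,
in the smooth category \cite{F} and in the analytic category \cite{SZ}.
All these results ask that derivatives of the generators be uniformly
close. For minimal actions, Theorem \ref{thm:main} gives a conjugacy of
the same regularity as in \cite{FM} on a weak neighborhood of $\rho$,
independent of $r$ and $\kappa$. The conjugacy is now small only in the
weak sense.

The closest recent work is by Lee and Miller
\cite[Theorem 1.4]{LM}, inspired by Rodriguez Hertz and Wang \cite{RW}.
They show that a $C^r$ action of a group with property $(T)$ which
preserves a probability measure and a measurable Riemannian metric
preserves a $C^{r-1-\kappa}$ metric, provided
$r\ge10\lfloor\dim X/4\rfloor+9$. Zimmer had shown earlier that, for
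volume preserving actions, a measurable invariant metric implies
discrete spectrum \cite{Z2}. Our main new step goes in the opposite
direction: it produces a measurable invariant metric from a measurable
factor. We then need the theorem of Lee and Miller for all $r>1$, and we
include a proof in that range. It also gives the following substitute
for Theorem \ref{thm:main} when $\rho$ is not minimal, which weakens the
closeness required in \cite[Theorem 1.3]{FM}.

\begin{theorem}\label{thm:jets}
Let $\G$ and $K$ be as above and $d\ge1$. There is
$\eps=\eps(\G,K,d)>0$ such that the following holds. Let $\rho'$ be a
$C^r$ action, $r>1$, on a closed connected Riemannian $d$-manifold of
volume one. Suppose that for each $s\in K$ we have
$\|D\rho'(s)(x)^{\pm1}\|\le1+\eps$ for $x$ outside a set of volume at
most $\eps$. Then $\rho'$ preserves a Riemannian metric which is
$C^{r-1-\kappa}$ for every $\kappa>0$.
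\end{theorem}

We outline the proof of Theorem \ref{thm:main}. Averaging an
equivariant embedding of $X$, as in \cite[Section 5.1]{FM}, produces an
invariant measure and a measurable map $\Psi$ as in Theorem
\ref{thm:factor}. The difficulty is that $\rho'$ might have nonzero
Lyapunov exponents, with $\Psi$ a space filling map constant on stable
manifolds. Moreover $\nu$ need not be ergodic, so that $\Psi$ is not
unique and some choices may be very irregular.

We therefore change $\Psi$ and $\nu$ at every scale. We record them, with
resolution $w$ in $Y$, as an invariant vector in a Hilbert space. Suppose
this vector varies little over distances $t$ in $X$. As $t\to0$, its
frequencies define an invariant measure on $T^*X$. The subbundle spanned
by that measure has an invariant metric, which gives an invariant way
of discarding high frequencies. Property $(T)$ turns the truncated
vector into an exactly invariant one. From it we build a vector of
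resolution $\Lambda w/M$ which varies little over distances $t/M$, where
$M$ is arbitrary and $\Lambda$ does not depend on $M$. By iteration, $w$
becomes almost as small as $t$. Since $Y$ has full dimension, this
prevents nearby points from separating at an exponential rate, and a
measurable invariant metric follows.

\medskip
\noindent{\bf Plan of the paper:} Section \ref{sec:defs} contains
preliminaries and states two intermediate theorems. They are proved in
sections \ref{sec:packets} and \ref{sec:metrics}, which can be read
independently. Section \ref{sec:conj} deduces the results above.
Appendix \ref{app} gives counterexamples and lists the cases we have not
settled. A reader interested only in $C^\infty$ actions may concentrate on
sections \ref{sec:packets} and \ref{sec:conj}.

\section{\bf Definitions and intermediate results}\label{sec:defs}

From now on $\G$ is discrete with property $(T)$, the set $K$ contains
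the identity, and $X$ is closed and connected of dimension $d\ge1$. When
only one action on $X$ is under discussion we write it as
$x\mapsto\g x$.

\medskip
\noindent{\bf On constants:} The letters $C$ and $c$ denote positive
constants which may change from line to line. They may depend on $\G$, $K$
and the manifolds. In sections \ref{sec:defs}--\ref{sec:metrics} they may
also depend on the action.

\subsection{Consequences of property $(T)$}

In a unitary or orthogonal representation of $\G$, let
$P=|K|^{-1}\sum_{s\in K}s$ and let $\Pi$ be the orthogonal projection on
the invariant vectors. Property $(T)$ provides $\lambda\in(0,1)$,
independent of the representation, such that
\begin{equation}\label{eq:gap}
\|P^n-\Pi\|\le\lambda^n,\qquad
\|v-\Pi v\|\le(1-\lambda)^{-1}\max_{s\in K}\|sv-v\|.
\end{equation}
We write $\g_n=s_n\cdots s_1$ for the random walk with independent steps
uniformly distributed on $K$. For a measure preserving action,
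$P^nf(z)$ is the expected value of $f(\g_nz)$. If the measure is finite,
$\Pi$ is the conditional expectation on invariant sets. We use the
following form of the classical concentration inequality for expanders.

\begin{lemma}\label{lem:conc}
Let $\G$ preserve a finite measure $\nu$ on $Z$, and let
$\varphi:Z\to\Ra$ be measurable with $|\varphi(sz)-\varphi(z)|\le\ell$
for $s\in K$. If $\Pi\one_{\varphi\le D}\ge1/2$ almost everywhere, then
$\Pi\one_{\varphi>D+\ell n}\le4\lambda^{2n}$ almost everywhere.
\end{lemma}

\begin{proof}
For an invariant set $Z'$, let $A=Z'\cap\{\varphi\le D\}$ and
$B=Z'\cap\{\varphi>D+\ell n\}$. Since $P^n\one_A$ vanishes on $B$,
\[
\tfrac12\nu(B)\le\langle(\Pi-P^n)\one_A,\one_B\rangle
\le\lambda^n\nu(Z')^{1/2}\nu(B)^{1/2}.
\]
So $\nu(B)\le4\lambda^{2n}\nu(Z')$ for every $Z'$, which is the claim.
\end{proof}

\subsection{Measurable metrics}

Let $\cS(V)$ be the space of inner products on a finite dimensional
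vector space $V$. Put $\dist(q,q')=(\sum\log^2\mu_i)^{1/2}$, where the
$\mu_i$ are the eigenvalues of $q'$ relative to $q$. Then $\cS(V)$ is a
simply connected complete manifold of nonpositive curvature, and linear
isomorphisms induce isometries. Inner products at distance at most $R$
define norms which agree up to a factor $e^{R/2}$. Every probability
measure on $\cS(V)$ has a natural barycenter, namely the minimum point
of the proper, strictly convex function
\[
q\mapsto\int\big(\sqrt{1+\dist(q,p)^2}-\sqrt{1+\dist(q_0,p)^2}\,\big)\,dp .
\]
It does not depend on the base point $q_0$.

Given a $C^1$ action on $X$, put $L=\max_{s\in K,x\in X}\|Ds(x)\|$ and
$\ell=1+2\sqrt d\log L$. If $V$ is a subspace of $T_xX$ or $T_x^*X$, each
$s\in K$ carries $g|_V$ to within distance $\ell$ of $g|_{sV}$.

\begin{lemma}\label{lem:metric}
Let $\G$ act on $X$ by $C^1$ diffeomorphisms preserving a finite measure
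$\nu$, and let $\cF$ be a measurable invariant subbundle of $TX$ or
$T^*X$, possibly of variable rank.
\begin{enumerate}
\item Suppose there is an equivariant measurable family of probability
measures, either on $\cS(\cF_x)$, or on $\cF_x$ with supports spanning
$\cF_x$. Then $\cF$ has a measurable invariant metric.
\item If $\cF$ has a measurable invariant metric, it has one, $h$, with
$\int\dist(h_x,g_x)^2d\nu\le C_0^2\nu(X)$, where $C_0=\ell/(1-\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the first case take barycenters. In the second, $d$ independent
samples span $\cF_x$ with positive probability. On this event they define
a surjection $\Ra^d\to\cF_x$, and hence a quotient inner product.
Conditioning on the event reduces the second case to the first.

(2) Let $h^0$ be invariant and $\varphi=\dist(h^0,g)$. The invariant sets
$\{\Pi\one_{\varphi\le j}\ge1/2\}$ increase to a conull set, and $\varphi$
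is square integrable on each by Lemma \ref{lem:conc}. Treating the
successive differences of these sets separately, we may assume
$\varphi\in L^2(\nu)$. The sections of $\cS(\cF)$ at finite $L^2$ distance
from $g$ form a complete CAT(0) space, in which the invariant sections
are a nonempty closed convex set. Let $h$ be its point nearest to $g$.

The section $V=\exp_h^{-1}g$ belongs to the orthogonal representation of
$\G$ on $L^2$ sections of $T_{h_x}\cS(\cF_x)$. Since $\exp_h(\tau\Pi V)$
is invariant for all $\tau\in\Ra$, the first variation formula gives
$\langle V,\Pi V\rangle=0$, so $\Pi V=0$. In nonpositive curvature
$\exp^{-1}$ is $1$-Lipschitz, so $\|sV-V\|\le\ell\,\nu(X)^{1/2}$ for
$s\in K$. Now apply (\ref{eq:gap}).
\end{proof}

This use of $\exp^{-1}$ is the usual proof of nonlinear Poincar\'e
inequalities; compare \cite{Gr}.

\subsection{The two steps of the proof}

\begin{theorem}\label{thm:step1}
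Under the hypotheses of Theorem \ref{thm:factor}, $\G$ preserves a
probability measure on $X$ together with a measurable metric on $TX$.
\end{theorem}

The invariant measure here need not be $\nu$.

\begin{theorem}\label{thm:step2}
Let $\G$ act on $X$ by $C^r$ diffeomorphisms, $r>1$, preserving a
probability measure and a measurable metric on $TX$. Then:
\begin{enumerate}
\item the image of $\G$ is precompact in $\Diff^1(X)$;
\item $\G$ preserves a metric which is $C^{r-1-\kappa}$ for every
$\kappa>0$;
\item if $\sigma:\G\to O(N)$ is a homomorphism and $\G$ acts on maps
$f:X\to\Ra^N$ by $\g f=\sigma(\g)\circ f\circ\g^{-1}$, then for smooth $f$
the sequence $P^nf$ converges in $C^{r'}$ for every $r'<r$.
\end{enumerate}
\end{theorem}

As explained above, (1) and (2) are due to Lee and Miller when $r$ is
large. In both proofs we put $\alpha=\min(r-1,1)$.

\section{\bf Proof of Theorem \ref{thm:step1}}\label{sec:packets}

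By the Mostow--Palais theorem \cite{Mo,Pa}, a smooth action of a compact
Lie group on a closed manifold embeds equivariantly in an orthogonal
representation. So we may assume that $Y\subset\Ra^N$ and that $\G$ acts
on $Y$ through $\sigma:\G\to O(N)$. By minimality the closure of
$\sigma(\G)$ is transitive on $Y$, so the normalized volume of $Y$ is its
only invariant probability measure. Fix $w_0\le1$ so small that the
nearest point projection to $Y$ is smooth on the $4w_0$-neighborhood of
$Y$.

\subsection{Packets}

Let $\cH=L^2(\Ra^N)$, with the unitary action induced by $\sigma$. For
$a\in Y$ let $\iota_w(a)\in\cH$ be the positive multiple of
$z\mapsto\exp(-2|z-a|^2/w^2)$ of norm one. The map $\iota_w$ is
equivariant, and
\begin{equation}\label{eq:gauss}
\langle\iota_w(a),\iota_w(a')\rangle=e^{-|a-a'|^2/w^2},\qquad
\|\iota_w(a)-\iota_w(a')\|\le\frac{\sqrt2\,|a-a'|}{w}.
\end{equation}
The group acts unitarily on $\cK=L^2(X,\vol;\cH)$ by
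\[
(\g^{-1}f)(x)=J_\g(x)^{1/2}\sigma(\g)^{-1}f(\g x).
\]

\begin{defn}
A {\em $w$-packet} is an invariant unit vector $f\in\cK$ of the form
$f(x)=\varrho(x)^{1/2}\iota_w(\Psi(x))$, with $\varrho\ge0$ and
$\Psi:X\to Y$ measurable.
\end{defn}

Equivalently, $\varrho\vol$ is an invariant probability measure for which
$\Psi$ is equivariant. So by hypothesis $w$-packets exist for all $w$.

Fix a smooth function $k\ge0$, supported in $[0,1)$, with
$\int_{\Ra^d}k(|v|)\,dv=1$. Let $\hat k$ be the Fourier transform of
$k(|v|)$. There is $c_0\in(0,1]$ such that
\begin{equation}\label{eq:khat}
0\le1-\hat k(\xi)\le\min(2,|\xi|^2),\qquad
1-\hat k(\xi)\ge c_0\ \text{ for }|\xi|\ge1 .
\end{equation}
Let $S_t$ be the operator on $\cK$ with scalar kernel
$k_t(x,y)=t^{-d}k(\dist(x,y)/t)$. For $\psi\in C(X)$ put
\[
\cE_t^\psi(f)=\iint\psi(x)\|f(x)-f(y)\|^2k_t(x,y)\,dx\,dy,
\qquad\cE_t=\cE_t^1 .
\]
For fixed $\psi$, as $t\to0$ we have, uniformly in $f$,
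\begin{equation}\label{eq:energy}
\cE_t^\psi(f)=2\langle\psi f,f\rangle
-2\,\mathrm{Re}\langle\psi S_tf,f\rangle+o(1)\|f\|^2 .
\end{equation}
For fixed $f$, $\cE_t(f)\to0$ as $t\to0$.

The next lemma replaces a vector close to a Gaussian by a narrower
Gaussian.

\begin{lemma}\label{lem:sharpen}
There is $C_1$ such that, for $0<w'\le w\le w_0$, there is a
$(C_1w/w')$-Lipschitz map $T:\cH\to\cH$ of the form
$T(u)=A(u)\,\iota_{w'}(a(u))$, with $a(u)\in Y$, having the following
properties. It commutes with $\G$ and with multiplication by positive
scalars. The function $A$ is $2$-Lipschitz, $0\le A(u)\le\|u\|$, and
$A=1/10$ on $\iota_w(Y)$.
\end{lemma}

\begin{proof}
For $a\in Y$ put $p_u(a)=\mathrm{Re}\langle u,\iota_w(a)\rangle$, and let
\[
A(u)=\big(\max_Yp_u-\tfrac9{10}\|u\|\big)_+,\qquad
\chi_u(a)=\big(p_u(a)-\tfrac8{10}\|u\|\big)_+ .
\]
Both are $2$-Lipschitz in $u$. If $A(u)=0$, put $T(u)=0$. Suppose
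$A(u)>0$, and let $a_u$ be a maximum point of $p_u$. If $\chi_u$ is
positive at $a$ and $a'$, then $\iota_w(a)$ and $\iota_w(a')$ are within
$\sqrt{0.4}$ of $u/\|u\|$, so $|a-a'|\le2w$ by (\ref{eq:gauss}). Also
$\chi_u\ge\|u\|/20$ within distance $w/30$ of $a_u$. Hence
$\int_Y\chi_u\ge c\|u\|w^{\dim Y}$. The center of mass of $\chi_u$ is
within $2w$ of $a_u$; let $a(u)$ be its projection to $Y$.

Only the Lipschitz bound needs proof. If $A(u)A(u')=0$, then
$\|Tu-Tu'\|\le2\|u-u'\|$. If $\|u-u'\|\ge\|u\|/100$, then
$\|Tu-Tu'\|\le\|u\|+\|u'\|\le201\|u-u'\|$. In the remaining case
$\chi_{u'}(a_u)>0$, so both $\chi_u$ and $\chi_{u'}$ are supported within
$2w$ of $a_u$. Since $|\chi_u-\chi_{u'}|\le2\|u-u'\|$, comparing the centers
of mass gives $|a(u)-a(u')|\le Cw\|u-u'\|/\|u\|$. By (\ref{eq:gauss}),
$\|Tu-Tu'\|\le(2+Cw/w')\|u-u'\|$.
\end{proof}

\subsection{Limits of operators}

Fix a non-principal ultrafilter $\omega$. The ultrapower $\cK_\omega$ is
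the Hilbert space of bounded sequences in $\cK$ modulo sequences whose
norms have $\omega$-limit zero. Both $\G$ and $C(X)$ act on it. The
following is a version of the standard construction of semiclassical
measures \cite{Ge}; see also \cite[II.5]{Co}. The group acts on $T^*X$ by
$\g\xi=\xi\circ(D\g)^{-1}$.

\begin{lemma}\label{lem:pvm}
Let $t_j\to0$. There is a projection valued measure $E$ on $T^*X$, acting
on $\cK_\omega$, with $E(T^*X)$ possibly a proper projection, such that:
\begin{enumerate}
\item $\g E(\Sigma)\g^{-1}=E(\g\Sigma)$ for $\g\in\G$ and Borel sets $\Sigma$;
\item $\psi E(\Sigma)=\int_\Sigma\psi\,dE$ for $\psi\in C(X)$;
\item for each $M\ge1$, the sequence $S_{t_j/M}$ acts as
$\int\hat k(\xi/M)\,dE(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $C_c(TX)$ a commutative $*$-algebra using fiberwise convolution and
$b^*(x,v)=\overline{b(x,-v)}$. Give it the norm
$\|b\|=\sup_x\int|b(x,v)|\,dv$. For small $t$ put
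\[
\Op_t(b)f(x)=\int_{T_xX}b(x,v)f(\exp_xtv)\,dv .
\]
Up to a factor tending uniformly to $1$, this operator has kernel
$t^{-d}b(x,t^{-1}\exp_x^{-1}y)$. Schur's test gives
$\limsup_{t\to0}\|\Op_t(b)\|\le\|b\|$. It also shows that a kernel which is
uniformly $o(t^{-d})$ and supported within $O(t)$ of the diagonal defines
an operator of norm $o(1)$. Comparing kernels, and using the uniform
continuity of $b$, $b'$ and $D\g$, we get in operator norm
\begin{gather*}
\Op_t(b)\Op_t(b')=\Op_t(b*b')+o(1),\qquad
\Op_t(b)^*=\Op_t(b^*)+o(1),\\
\g\Op_t(b)\g^{-1}=\Op_t(\g b)+o(1).
\end{gather*}
Here $\g b$ is the push-forward of the fiberwise measure $b\,dv$ by $D\g$.

Thus $\pi(b)=(\Op_{t_j}(b))_j$ is a bounded $*$-representation on
$\cK_\omega$. The characters of the completed algebra are the maps
$b\mapsto\hat b(\xi)=\int b(x,v)e^{i\xi(v)}dv$, for $\xi\in T_x^*X$. As
$\pi(b)$ is normal, its norm is at most the spectral radius
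$\sup|\hat b|$. The functions $\hat b$ are dense in $C_0(T^*X)$, so $\pi$
extends to a representation of $C_0(T^*X)$. Let $E$ be its spectral
measure. Then (1) follows from
$\widehat{\g b}(\g\xi)=\hat b(\xi)$, and (2) from
$\psi\Op_t(b)=\Op_t(\psi b)$. Finally $S_{t/M}=\Op_t(b)+o(1)$ for
$b(x,v)=M^dk(M|v|)$, which gives (3).
\end{proof}

\subsection{Improving a packet}

Put $\eps_0=10^{-4}c_0$. The point of the next proposition is that
$\Lambda$ is independent of $M$.

\begin{proposition}\label{prop:improve}
There is $\Lambda\ge1$ such that for every $M\ge\Lambda$ there is $t_0>0$
with the following property. If $t\le t_0$, $w\le w_0$, and some
$w$-packet has $\cE_t\le\eps_0$, then some $(\Lambda w/M)$-packet has
$\cE_{t/M}\le\eps_0$.
\end{proposition}

\begin{proof}
Put $\eps=10^{-4}\eps_0$ and $R=C_0/\sqrt\eps$. Choose $\Lambda\ge1$ with
\[
C_1^2(2e^{2R}+4)\Lambda^{-2}\le10^{-3}\eps_0 .
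\]
Suppose that the conclusion fails for some $M\ge\Lambda$. Then there are
$t_j\to0$, $w_j\le w_0$ and $w_j$-packets $f_j$ with
$\cE_{t_j}(f_j)\le\eps_0$, while no $(\Lambda w_j/M)$-packet has
$\cE_{t_j/M}\le\eps_0$.

Let $f=(f_j)\in\cK_\omega$, let $E$ be given by Lemma \ref{lem:pvm}, and
put $\fm(\Sigma)=\|E(\Sigma)f\|^2$. Since $f$ is invariant, $\fm$ is an
invariant measure on $T^*X$, of mass at most one. By (\ref{eq:energy}),
$1-\int\hat k\,d\fm\le\eps_0/2$. By (\ref{eq:khat}) this implies
\[
\fm\{|\xi|\le1\}\ge1-\frac{\eps_0}{2c_0}=1-\tfrac12\,10^{-4}.
\]

Let $\bar\fm$ be the projection of $\fm$ to $X$. Let $\cF_x\subset T_x^*X$
be the span of the support of the conditional measure of $\fm$ over $x$.
By Lemma \ref{lem:metric}, $\cF$ has an invariant metric $h$ with
$\int\dist(h,g)^2d\bar\fm\le C_0^2$. So the set
$X_1=\{\dist(h,g)\le R\}$ satisfies $\bar\fm(X\setminus X_1)\le\eps$.
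The set
\[
\Sigma=\{\xi\in\cF:|\xi|_h\le e^{R/2}\}
\]
is invariant modulo $\fm$-null sets. Over $X_1$ it contains
$\cF\cap\{|\xi|\le1\}$ and is contained in $\{|\xi|\le e^R\}$. Therefore
$f'=E(\Sigma)f$ is invariant, and
$\|f-f'\|^2=1-\fm(\Sigma)\le10^{-4}$.

Represent $f'$ by a sequence $(f_j')$. By (\ref{eq:gap}) the sequence
$(\Pi f'_j)$ represents the same vector, so we may assume that every
$f_j'$ is invariant. Choose a continuous $\psi:X\to[0,1]$ with
$\int|\psi-\one_{X_1}|\,d\bar\fm\le\min(\eps,M^{-2})$. By
(\ref{eq:energy}), Lemma \ref{lem:pvm} and (\ref{eq:khat}),
\begin{equation}\label{eq:smooth}
\lim_\omega\cE^\psi_{t_j/M}(f_j')
=2\int_\Sigma\psi\,\big(1-\hat k(\xi/M)\big)\,d\fm
\le\frac{2e^{2R}+4}{M^2}.
\end{equation}

Let $T_j$ be the map of Lemma \ref{lem:sharpen} for $w=w_j$ and
$w'=\Lambda w_j/M$, and put $f_j''(x)=T_j(f_j'(x))$. This vector is
invariant, because $T_j$ is homogeneous and equivariant. Since $A$ is
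$2$-Lipschitz and $A(f_j(x))=\|f_j(x)\|/10$,
\[
\lim_\omega\|f_j''\|\ge\tfrac1{10}-2\|f-f'\|\ge0.08 .
\]
The Lipschitz constant of $T_j$ is at most $C_1M/\Lambda$. So
(\ref{eq:smooth}) and the choice of $\Lambda$ give
$\lim_\omega\cE^\psi_{t_j/M}(f_j'')\le10^{-3}\eps_0$. From
$\|f_j''(x)\|\le\|f_j'(x)\|$ we get
\[
\lim_\omega\cE^{1-\psi}_{t_j/M}(f_j'')\le4\langle(1-\psi)f',f'\rangle
=4\int_\Sigma(1-\psi)\,d\fm\le8\eps\le10^{-3}\eps_0 .
\]
As $2\cdot10^{-3}<(0.08)^2$, for some $j$ the vector $f_j''/\|f_j''\|$ is a
$(\Lambda w_j/M)$-packet with $\cE_{t_j/M}\le\eps_0$. This is a
contradiction.
\end{proof}

\subsection{Return probabilities and the measurable metric}

\begin{proof}[Proof of Theorem \ref{thm:step1}]
Let $M\ge\Lambda$ be large, to be specified below. Take a $w_0$-packet
and $t\le t_0$ so small that this packet has $\cE_t\le\eps_0$. Iterating
Proposition \ref{prop:improve}, we get $w_j$-packets $f_j$ with
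$\cE_{t_j}(f_j)\le\eps_0$, where
\[
t_j=tM^{-j},\qquad w_j=w_0\Lambda^jM^{-j}.
\]

Let $\G$ act unitarily on $L^2(X\times X)$, by the diagonal action with the
factor $J_\g(x)^{1/2}J_\g(y)^{1/2}$. The function
$Q_j(x,y)=\langle f_j(x),f_j(y)\rangle$ is invariant. The measure and map
that define $f_j$ determine an invariant probability measure on $Y$, which
must be the normalized volume. Hence
\[
\|Q_j\|^2=\int_Y\!\int_Ye^{-2|a-a'|^2/w_j^2}\,da\,da'
\le Cw_j^{\dim Y}\le Cw_j^d .
\]
By (\ref{eq:energy}),
$\langle Q_j,k_{t_j}\rangle=\langle S_{t_j}f_j,f_j\rangle\ge1/2$ for large
$j$. So $\|\Pi k_{t_j}\|^2\ge cw_j^{-d}$, and for every $n$
\begin{equation}\label{eq:return}
t_j^d\,\langle P^{2n}k_{t_j},k_{t_j}\rangle
\ge t_j^d\,\|\Pi k_{t_j}\|^2\ge c\,(t/w_0)^d\Lambda^{-jd}.
\end{equation}

We now linearize. By the chain rule there is $L_1>1$ such that, for
$\g\in K^n$, the $C^{1+\alpha}$ norm of $\g$ and the $\alpha$-H\"older
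constant of $\log J_\g$ are at most $L_1^n$. Let
$\beta=\alpha/(4\log L_1)$ and $n_j=\lfloor\beta\log(1/t_j)\rfloor$, so that
$L_1^{2n_j}t_j^\alpha\to0$. For $\g\in K^{2n_j}$ and $y=\exp_xt_jv$ with
$|v|\le1$, we have uniformly as $j\to\infty$
\[
\dist(\g x,\g y)=t_j\big(|D\g(x)v|+o(1)\big),\qquad
J_\g(y)=(1+o(1))J_\g(x).
\]
Let $\chi$ be the indicator function of $\{|v|\le2\}\subset TX$. For large
$j$ it follows that
\[
t_j^d\,\langle\g^{-1}k_{t_j},k_{t_j}\rangle
\le C\int_X\int_{T_xX}\chi(v)\chi(D\g\,v)J_\g(x)\,dv\,dx
=C\langle\g^{-1}\chi,\chi\rangle .
\]
The last product is taken in the unitary representation on $L^2(TX)$; note
that the Jacobian of $D\g$ as a map of $TX$ is $J_\g^2$.

Suppose that $\Pi\chi=0$. Averaging over $\g$ and using (\ref{eq:return}),
we get $(t/w_0)^d\Lambda^{-jd}\le C\lambda^{2n_j}$ for all large $j$. Since
$n_j=\beta j\log M+O(1)$, this forces
\[
2\beta\log(1/\lambda)\log M\le d\log\Lambda .
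\]
Neither $\beta$ nor $\Lambda$ depends on $M$, so we can choose $M$ for which
this fails. Therefore $\Pi\chi\ne0$, and $|\Pi\chi|^2$ is the density of a
finite nonzero invariant measure on $TX$. Its conditional measures on the
fibers are absolutely continuous, so their supports span. Lemma
\ref{lem:metric} completes the proof.
\end{proof}

\section{\bf From measurable metrics to smooth metrics}\label{sec:metrics}

In this section we prove Theorem \ref{thm:step2}. As in \cite{LM}, we first
obtain control on an open set and then use connectedness. The local step
here is an induction on scales along the random walk.

Let $\cM\to X$ be the bundle with fibers $\cS(T_xX)$. For $q$ over $x$, call
$H(q)=\dist(q,g_x)$ the {\em height} of $q$. A generator changes heights by
at most $\ell$. The measure
\[
dm=\frac{\vol_q}{\vol_{g_x}}\,dq\,d\vol(x),
\]
where $dq$ is the Riemannian measure of the fiber, is preserved by all
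$C^1$ diffeomorphisms of $X$. For $q,q'$ over nearby points $x,x'$ put
$\Delta(q,q')=\dist(x,x')+\dist(\tau q,q')$, where $\tau$ is parallel
transport along the short geodesic. Then
$|H(q)-H(q')|\le\Delta(q,q')$. We write $B(q,t)=\{q':\Delta(q,q')<t\}$.
For small $t$,
\begin{equation}\label{eq:ball}
m(B(q,t))\ge ce^{-CH(q)}\,t^{\dim\cM}.
\end{equation}
Below, $R$ denotes a large integer.

\subsection{A local bound on derivatives}

\begin{lemma}\label{lem:shadow}
For every $B>0$ there is $A\ge B$ such that the following holds for large
$R$. Let $\g_i=s_i\cdots s_1$ with $s_i\in K$, and suppose that
$H(\g_iq)\le R+1$ for $0\le i\le n$, where $n\le R^2$. If
$\Delta(q,q')\le e^{-AR}$, then $\Delta(\g_iq,\g_iq')\le e^{-BR}$ for
$i\le n$.
\end{lemma}

\begin{proof}
Let $q_i=\g_iq$ and $q_i'=\g_iq'$ lie over $x_i$ and $\exp_{x_i}v_i$.
Taylor's formula gives $|v_i-Ds_i\,v_{i-1}|\le C|v_{i-1}|^{1+\alpha}$. Since
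$Ds_i$ is an isometry from $q_{i-1}$ to $q_i$,
\[
|v_i|_{q_i}\le|v_{i-1}|_{q_{i-1}}\big(1+Ce^R|v_{i-1}|^\alpha\big).
\]
If $A$ is large, induction gives $|v_i|\le2e^{R+1-AR}$ for $i\le n$.

Read through parallel transport, the derivative of $s_i$ at
$\exp_{x_{i-1}}v_{i-1}$ is $Ds_i(x_{i-1})\circ(1+\Theta)$ with
$\|\Theta\|\le C|v_{i-1}|^\alpha$. The map $1+\Theta$ acts isometrically on
$\cS(T_{x_{i-1}}X)$ and moves $q_{i-1}$ by at most $Ce^R|v_{i-1}|^\alpha$. So
$\dist(\tau q_i,q_i')$ increases by at most this amount at each step. Sum
over $i\le R^2$ and take $A$ large.
\end{proof}

Put $\beta_0=2\log(1/\lambda)/(3\ell)$ and $\eta_R=e^{-\beta_0R}$. Given
$D\ge0$, let $\Phi=\min(1,(D+1-H)_+)$, a compactly supported function on
$\cM$. Let $\mathrm{esc}_R(q)$ be the probability that $H(\g_iq)>R$ for some
$0\le i\le R^2$. Define
\[
\cG(R,\theta)=\{p\in\cM:\mathrm{esc}_R(p)\le\eta_R,\ P^{R^2}\Phi(p)\ge\theta\}.
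\]

Consider an invariant measure on $\cM$ which is either $m$ or a probability
measure. Let $u=\Pi\Phi$ for this measure, chosen to be invariant everywhere.
Let $Z=\{u\ge\theta\}$ with $\theta\ge1/2$; it has measure at most
$4\|\Phi\|^2$. Put
\[
E_1=Z\cap\{\mathrm{esc}_{R+1}>\eta_{R+1}\},\qquad
E_2=\{|P^{(R+1)^2}\Phi-u|>\eta_R\}.
\]
Lemma \ref{lem:conc} gives $\Pi\one_{H>R}\le C(D)\eta_R^3$ on $Z$. We also have
$\mathrm{esc}_R\le\sum_{i\le R^2}P^i\one_{H>R}$. So by Markov's inequality and
(\ref{eq:gap}), for $R$ large in terms of $D$,
\begin{equation}\label{eq:typical}
\begin{gathered}
\Pi\one_{E_1}\le\eta_R,\qquad
\|\one_{E_2}\|\le\lambda^{R^2}\|\Phi\|/\eta_R,\\
Z\setminus(E_1\cup E_2)\subset\cG(R+1,\theta-\eta_R).
\end{gathered}
\end{equation}

Let $A_1$ be given by Lemma \ref{lem:shadow} for $B=\max(1,\beta_0)$, and
$A_2$ for $B=2A_1$. Let $\cN(R,\theta)$ be the union of the balls
$B(p,e^{-A_1R})$ with $p\in\cG(R,\theta)$. If $q\in\cN(R,\theta)$, then by
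Lemma \ref{lem:shadow} the walk from $q$ stays at height at most $R+1$ up to
time $R^2$ with probability at least $1-\eta_R$, and
\begin{equation}\label{eq:nbhd}
P^{R^2}\Phi(q)\ge\theta-2\eta_R .
\end{equation}

\begin{lemma}\label{lem:induct}
Let $R$ be large in terms of $D$, let $\theta\ge3/4$, and let
$q\in\cN(R,\theta)$. Then $\g_{R^2}q\in\cN(R+1,\theta-6\eta_R)$ with
probability at least $1-4\eta_R$.
\end{lemma}

\begin{proof}
Put $n=R^2$ and $\cU=B(q,e^{-A_2R})$. For $q'\in\cU$, Lemma \ref{lem:shadow}
shows that with probability at least $1-\eta_R$
\begin{equation}\label{eq:close}
\Delta(\g_nq,\g_nq')\le e^{-2A_1R}<e^{-A_1(R+1)}.
\end{equation}
With (\ref{eq:nbhd}), this gives $P^n\Phi(q')\ge\theta-4\eta_R$.

Apply (\ref{eq:typical}) to $m$ and $Z=\{u\ge\theta-5\eta_R\}$. The three
functions $P^n\Phi-u$, $(P^n-\Pi)\one_{E_1}$ and $P^n\one_{E_2}$ have $L^2$
norm at most $C(D)\lambda^n/\eta_R$. So all are at most $\eta_R$ in absolute
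value outside a set of measure $C(D)\lambda^{2R^2}\eta_R^{-4}$. By
(\ref{eq:ball}), $m(\cU)\ge e^{-CR}$, which is larger. Hence there is
$q'\in\cU$ with $q'\in Z$ and $P^n\one_{E_1\cup E_2}(q')\le3\eta_R$. Since $Z$
is invariant, $\g_nq'\in\cG(R+1,\theta-6\eta_R)$ with probability at least
$1-3\eta_R$. Combine this with (\ref{eq:close}).
\end{proof}

Let $W_C$ be the closed set of $x\in X$ such that $\|D\g(x)^{\pm1}\|\le C$
for all $\g\in\G$.

\begin{proposition}\label{prop:local}
For every $D$, and every $R$ large in terms of $D$, there is $C=C(D,R)$ such
that $\cG(R,9/10)$ projects into the interior of $W_C$.
\end{proposition}

\begin{proof}
We may assume $\sum_{j\ge R}\eta_j\le1/100$. Let $p\in\cG(R,9/10)$ lie over
$x$; in particular $H(p)\le R$. Put $t=e^{-A_1R}$ and $\cU=B(p,t)$. Let
$q\in\cU$ and $j>R$. By Lemma \ref{lem:induct} and the Markov property, the
walk from $q$ lies in $\cN(j,0.84)$ at time $R^2+\dots+(j-1)^2$ with
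probability at least $0.96$. By (\ref{eq:nbhd}), $P^n\Phi(q)>2/3$ for
infinitely many $n$.

By (\ref{eq:gap}), $P^n\Phi\to u$ on an invariant $m$-conull set. Let $Z$ be
the part of this set where $u\ge2/3$. Then $Z$ is invariant,
$m(Z)\le4\|\Phi\|^2$, and $Z$ contains almost all of $\cU$. Two points of $Z$
in the same fiber are at distance at most $2D+2$. Indeed, for large $n$ each
is sent into $\{H\le D+1\}$ by $\g_n$ with probability greater than $1/2$, so
some element of $\G$ sends both there.

Let $U$ be the ball of radius $t/2$ about $x$. Over almost every $y\in U$, the
set $Z$ has a point of height at most $R+1$, and hence all its points have
height at most $R+2D+3$. By invariance of $Z$ and continuity of $D\g$,
\begin{equation}\label{eq:returns}
\|D\g(y)^{\pm1}\|\le C':=e^{R+D+2}\qquad\text{whenever }y,\g y\in U .
\end{equation}

Let $U_0$ be the ball of radius $t/(10C')$ about $x$, and $\cU_0$ the part of
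$\cU$ over $U_0$. Choose $l=l(D,R)$ with $\lambda^l<m(\cU_0)/m(Z)$. Pairing with
$\one_Z$ shows that $\|\Pi\one_{\cU_0}\|^2\ge m(\cU_0)^2/m(Z)$. So for every
$\g\in\G$
\[
\langle P^l\one_{\g\cU_0},\one_{\cU_0}\rangle
\ge\|\Pi\one_{\cU_0}\|^2-\lambda^lm(\cU_0)>0 .
\]
Thus there are $\g'\in K^l$ and $y_0\in U_0$ with $\g'\g y_0\in U_0$. Join
$y_0$ to any point of $U_0$ by a path in $U_0$ of length at most $t/(5C')$. By
(\ref{eq:returns}), as long as the image of the path under $\g'\g$ stays in
$U$, it has length at most $t/5$. So it cannot leave $U$. Hence
$\g'\g U_0\subset U$, and $U_0\subset W_{C'L^l}$.
\end{proof}

\subsection{The global bound and regularity}

\begin{proof}[Proof of Theorem \ref{thm:step2}]
We first claim that there is $C_2$ with the following property: every
invariant probability measure $\nu$ admitting a measurable invariant metric
gives positive mass to the interior of $W_{C_2}$. Take $h$ as in Lemma
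\ref{lem:metric}(2). The image of $\nu$ under the section $h$ is an invariant
probability measure on $\cM$. For $D=10C_0$ we have $\int\Phi\ge0.99$ for this
measure, so $Z=\{u\ge0.95\}$ has measure at least $0.8$. By
(\ref{eq:typical}), $\cG(R,9/10)$ has positive measure for a large $R$ which
does not depend on $\nu$. Proposition \ref{prop:local} proves the claim.

Let $W=\bigcup_CW_C$. It is nonempty by the claim. If $x\in W$, the orbit of
$g_x$ has bounded height, so $g_x\in\cG(R,1)$ for large $D$ and $R$. By
Proposition \ref{prop:local}, $x$ is an interior point of some $W_C$. In
particular $W$ is open.

By the chain rule, the orbit of a point of $W_C$ lies in $W_{C^2}$. So the
orbit closure $O$ of any $x\in W$ is a compact subset of $W$, and derivatives
are uniformly bounded near $O$. Thus $\G$ is equicontinuous on $O$ and
preserves a probability measure there. For $y\in O$ the set
$\{\g^{-1}g_{\g y}\}$ is bounded in $\cS(T_yX)$, and its circumcenter defines a
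measurable invariant metric. By the claim $O$, and hence $\G x$, meets the
interior of $W_{C_2}$. So $x\in W_{C_2^2}$. Therefore $W=W_{C_2^2}$ is also
closed, and $W=X$.

Derivatives are now uniformly bounded. Circumcenters give a measurable
invariant metric $h$ on all of $X$, uniformly equivalent to $g$, and its
volume is invariant. For the rest of the proof we may assume $r<\infty$. We use
the composition inequality
\[
\|\varphi\circ\psi\|_r\le C\big(\|\varphi\|_r\|\psi\|_1^r
+\|\varphi\|_1\|\psi\|_r+\|\varphi\|_0\big)
\]
for H\"older norms \cite[Appendix A]{Ho}. It shows that
$N(n)=\max_{\g\in K^n}\|\g\|_r$ satisfies $N(2n)\le CN(n)$. So $N$ grows
polynomially.

For $f$ as in (3), $P^nf$ converges exponentially fast in $L^2(\vol_h)$ and
grows polynomially in $C^r$. For $r'<r$ we have the interpolation inequality
$\|\cdot\|_{r'}\le C\|\cdot\|_{L^2}^{\theta}\|\cdot\|_r^{1-\theta}$ with some
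$\theta>0$. Applied to $P^{n+1}f-P^nf$, it proves (3). This use of
interpolation follows \cite[Section 6]{FM}.

Choose a smooth family of bilinear forms $B$ on $T_xX\times T_yX$, for
$(x,y)\in X\times X$, equal to $g$ on the diagonal. The same argument, with the
$L^2$ norm defined by $h$, shows that $P^nB$ converges in $C^{r'}$, for every
$r'<r-1$, to an invariant family $B_\infty$. Its restriction $g'$ to the
diagonal is a limit of averages of the metrics $\g^*g$, so is positive
definite. This proves (2).

The function $Q(v,w)=g'(v,v)+g'(w,w)-2B_\infty(v,w)$ on $TX\times TX$ is
continuous and invariant, and vanishes on the diagonal. Let $v_j,w_j$ be unit
vectors whose distance in $TX$ tends to zero, and let $\g_j\in\G$. Since $\G$ is
uniformly Lipschitz, any limit point $(v,w)$ of $(D\g_jv_j,D\g_jw_j)$ lies over
a single point of $X$. Then $g'(v-w,v-w)=Q(v,w)=0$, so $v=w$. Thus the maps
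$D\g$ are equicontinuous on the unit tangent bundle, and (1) follows from the
Arzel\`a--Ascoli theorem.
\end{proof}

\section{\bf Measurable factors and conjugacy}\label{sec:conj}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
By Theorems \ref{thm:step1} and \ref{thm:step2}, the closure $G$ of the image of
$\G$ in $\Diff^1(X)\times\Isom(Y)$ is compact. A compact group of $C^1$
diffeomorphisms of a connected manifold is a Lie group, and its action is
$C^1$ \cite[Chapter V]{MZ}. So $G$ is a Lie group with a $C^1$ action on $X$
and a transitive action on $Y$. As before we embed $Y$ equivariantly in
$\Ra^N$.

The group $G$ preserves $\nu$ and acts continuously on $L^2(\nu;\Ra^N)$, so it
fixes $\Psi$. By Fubini's theorem there is $x\in X$ such that
$\g^{-1}\Psi(\g x)=\Psi(x)$ for almost every $\g\in G$. Replacing $\g$ by
$\g\g_0$, with $\g_0$ in the stabilizer $G_x$, shows that $G_x$ fixes $\Psi(x)$.
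So $\Psi'(\g x)=\g\Psi(x)$ defines an equivariant $C^1$ submersion from the
compact submanifold $Gx$ onto $Y$. As $\dim Y\ge d$, the orbit $Gx$ is open.
Hence $Gx=X$, $\dim Y=d$, and $\Psi'$ is a local diffeomorphism and a covering
map. The measure $\nu$ is the image of Haar measure, so it is equivalent to
volume and $\Psi=\Psi'$ almost everywhere.

Since $G$ is transitive on $X$, the space of continuous equivariant maps
$X\to\Ra^N$ is finite dimensional. The operator $P$ fixes these maps and does
not increase the uniform norm. So the limits $\lim P^nf$, for $f$ smooth, form
a dense linear subspace of this space, and hence all of it. By Theorem
\ref{thm:step2}(3), $\Psi'$ is $C^{r'}$ for every $r'<r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof constants do not depend on $\rho'$. Let $i:X\to\Ra^N$ be a smooth
embedding, equivariant for $\rho$ and some $\sigma:\G\to O(N)$. Let $\G$ act
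unitarily on $L^2(X;\Ra^N)$ by
\[
(\g^{-1}f)(x)=J_{\rho'(\g)}(x)^{1/2}\,\sigma(\g)^{-1}f(\rho'(\g)x),
\]
and on $L^2(X)$ by the same formula without $\sigma$. This use of square roots
of densities goes back to \cite{Se,KLZ}. Since $(\sqrt J-1)^2\le|J-1|$, each
generator moves the vectors $1$ and $i$ by at most $C\sqrt\delta$. By
(\ref{eq:gap}), the invariant vectors $\varphi=\Pi1$ and $f=\Pi i$ satisfy
\[
\|\varphi-1\|+\|f-i\|\le C\sqrt\delta .
\]

On the invariant set $\{\varphi>0\}$, the map $f/\varphi$ intertwines $\rho'$
and $\sigma$. Let $Z$ be the subset where it takes values in a fixed invariant
tubular neighborhood of $i(X)$. On $Z$, let $\Psi$ be the composition of
$f/\varphi$ with the nearest point projection and $i^{-1}$. Then $Z$ is
$\rho'$-invariant and $\Psi$ intertwines $\rho'$ and $\rho$. Where
$|\varphi-1|\le1/2$ we have $|f/\varphi-i|\le C(|f-i|+|\varphi-1|)$. Therefore
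\[
\vol(X\setminus Z)\le C\delta,\qquad
\int_Z\dist(\Psi x,x)\,d\vol\le C\sqrt\delta .
\]
If $\delta_0$ is small, we can normalize $\varphi^2\one_Z\vol$ to a
$\rho'$-invariant probability measure $\nu$. Its density is within
$C\sqrt\delta$ of $1$ in $L^1$. By Theorem \ref{thm:factor}, $Z$ is conull and
$\Psi$ agrees almost everywhere with a covering map $X\to X$ of the required
regularity.

Let $G^0$ be the identity component of the closure of $\rho(\G)$. The subgroup
$\rho^{-1}(G^0)$ has finite index in $\G$, so it has property $(T)$ and finite
abelianization. Its image is dense in $G^0$, so $G^0$ is semisimple. As $G^0$ is
transitive on $X$, the group $\pi_1(X)$ is finite. A covering map $X\to X$ is
injective on $\pi_1(X)$, hence bijective on it, and so $\Psi$ is a
diffeomorphism. Finally $\Psi_*\nu=\vol$ by unique ergodicity of $\rho$. Thus
$J_\Psi$ is the density of $\nu$, and $d_w(\Psi,\Id)\le C\sqrt\delta$.
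\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
Let $\chi$ be the indicator function of $\{H\le1\}\subset\cM$. The measure
$m\{H\le b\}$ depends only on $b$ and $d$, and is continuous in $b$. At a point
where $\|D\rho'(s)^{\pm1}\|\le1+\eps$, the generator $s$ changes heights by at
most $2\sqrt d\,\eps$. So for $\eps$ small in terms of $\lambda$ and $d$,
\[
\langle P\chi,\chi\rangle\ge(1-\eps)\,m\{H\le1-2\sqrt d\,\eps\}
>\lambda\|\chi\|^2 .
\]
Hence $\Pi\chi\ne0$, and $(\Pi\chi)^2m$ is a finite nonzero invariant measure on
$\cM$. Disintegrate it over $X$, and apply Lemma \ref{lem:metric}(1) and Theorem
\ref{thm:step2}.
\end{proof}

\appendix
\section{Examples and remaining questions}\label{app}

We use the disc theorem \cite[Chapter 8]{Hi}: in a connected oriented manifold
of dimension at least two, two families of $n$ disjoint orientation preserving
embeddings of a closed disc differ by a diffeomorphism. It applies equally to
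cubes, which we may thicken to discs.

\subsection{Minimality is needed}

Let $\G=SL_3(\Za)$ and let $\rho$ be the trivial action on $\Ta^4$. Let $\rho_0$
be the product of the linear action on $\Ta^3$ and the trivial action on $S^1$.
Divide $\Ta^4$ into $n^4$ congruent cubes, and also into $n^4$ congruent slabs
$\Ta^3\times I_i$, each cut open to a box. Shrink all cubes and boxes by the
ratio $1-1/n$, obtaining $Q_i$ and $Q_i'$. Choose a diffeomorphism $\varphi_n$
mapping each $Q_i$ affinely onto $Q_i'$, with Jacobian one.

The action $\rho_0$ preserves volume and each slab. So outside a set of volume
$O(1/n)$, the map $\varphi_n^{-1}\rho_0(s)\varphi_n$ has Jacobian one and keeps
points in their own cubes. Since its Jacobian has integral one, it tends to the
identity for $d_w$. But $\rho_0$ has elements of positive entropy, so it is not
topologically conjugate to any isometric action.

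\subsection{The Jacobians are needed}

Let $\G$ be the special orthogonal group over $\Za[\sqrt2]$ of the form
$x_1^2+x_2^2+x_3^2-\sqrt2(x_4^2+x_5^2)$. It is a lattice in $SO(3,2)$, so it has
property $(T)$. Its Galois conjugate is dense in $SO(5)$, which gives a minimal
isometric action $\rho$ on $S^4$. Let $\rho_0$ be the action of
$\G<SL_5(\Ra)$ on the sphere of rays in $\Ra^5$. It is faithful and analytic,
and is not equicontinuous.

Given $\eta>0$, take disjoint closed discs $Q_1,\dots,Q_n$ of diameter less than
$\eta$ and total volume greater than $1-\eta$. Put $Q_{i,e}=Q_i$. For
$s\in K\setminus\{e\}$ choose small disjoint discs $Q_{i,s}$ in the complement of
$\bigcup Q_i$, each within $2\eta$ of $\rho(s)Q_i$. Generic points have trivial
stabilizer under $\rho_0$, so there are small discs $D_i$ such that all the
$\rho_0(s)D_i$, $s\in K$, are disjoint. Choose a diffeomorphism $\varphi$ with
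$\varphi(Q_{i,s})=\rho_0(s)D_i$. Then $\varphi^{-1}\rho_0(s)\varphi$ is within
$3\eta$ of $\rho(s)$ on $\bigcup Q_i$. So conjugates of $\rho_0$ converge to
$\rho$ in measure, although $\rho_0$ is not conjugate to $\rho$.

\subsection{What is not proved}

These examples converge in measure, and say nothing about uniform convergence.
We do not know whether a smooth action which is $C^0$ close to a minimal
isometric action must be conjugate to it when the Jacobians are not controlled.
Nor do we treat $C^0$ perturbations of non-minimal actions, for which the
conjugacy theorem of \cite{FM} is not superseded here. Finally, we leave open the
case $r=1$. H\"older continuity of the derivative is used in the linearization at
the end of section \ref{sec:packets} and throughout section \ref{sec:metrics}.

\end{document}
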